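\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\newtheorem{remark}[thm]{Remark}

\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Pp}{\mathcal P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Homeo}{\mathrm{Homeo}}

\title{Deforming $C^{1,0}$-foliations into contact structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a cooriented $C^{1,0}$-foliation of a closed oriented 3-manifold is the endpoint of a continuous path of positive contact structures, and of a path of negative ones, provided it has finitely many torus leaves and no holonomy-free minimal set of spheres, planes or annuli. For these foliations, which include all Reebless foliations of hyperbolic 3-manifolds, this replaces the sequences in the approximation theorems of Eliashberg--Thurston, Kazez--Roberts and Bowden by paths. A converse holds up to monotone equivalence: all foliations in a class can be deformed if and only if the class has no torus leaf and no such minimal set.
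\end{abstract}

\maketitle

\section{Introduction}

Eliashberg and Thurston showed in \cite{ET} that the tangent plane field of a cooriented $C^2$-foliation of a closed oriented 3-manifold is a $C^0$ limit of positive contact structures, and of negative ones, unless the leaves are spheres. Many of the foliations met in practice are only $C^{1,0}$, which means that the tangent plane field exists and is continuous. In \cite{KR1}, Kazez and Roberts produced nearby contact structures for the $C^{1,0}$-foliations that they call bracketed. Bowden \cite{B} and, independently, Kazez and Roberts \cite{KR2} then extended the approximation theorem to $C^{1,0}$-foliations in general.

These theorems give a sequence of contact structures. Both \cite{ET} and \cite{KR1} distinguish such an approximation from the following stronger relation.

\begin{definition}
A {\sl positive (negative) contact deformation} of a foliation $\F$ is a $C^0$-continuous family of plane fields $\xi_t$, $0\le t\le 1$, such that $\xi_0=T\F$ and $\xi_t$ is a smooth positive (negative) contact structure for every $t>0$.
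\end{definition}

Much less is known about deformations. They exist for $C^2$-foliations with enough holonomy \cite[Proposition 2.9.2]{ET}. They do not exist for linear foliations of $T^3$ without closed leaves, by a result of Vogel \cite[Corollary 9.11]{V}. These are the two existence results recorded in the recent survey \cite{M}. Vogel's uniqueness theorem \cite{V}, and its refinement by Bowden and Massoni \cite{BM}, connect nearby contact structures by isotopies. They assume more regularity than $C^{1,0}$, and they do not assert that the isotopies shrink to the foliation.

In this paper we show, roughly, that a $C^{1,0}$-foliation has contact deformations of both signs unless it contains a sphere, infinitely many tori, or a holonomy-free lamination by planes or annuli. No holonomy is required of the compact leaves, and there may be infinitely many of higher genus. We also show that a torus leaf, or any one of the other excluded minimal sets, obstructs deformation for some monotone equivalent foliation. Precise statements are in \S\ref{overview}.

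As in \cite{ET,KR1}, we create contact zones near the minimal sets and then spread them over the manifold. Three things are needed to do this continuously in $t$.

First, we replace $\F$, once and for all, by a blown up foliation whose tangent plane field is Lipschitz. Blowing up leaves to insert holonomy is the method of \cite{B,KR2}, and the Lipschitz transverse coordinates come from an averaging trick of Deroin, Kleptsyn and Navas \cite{DKN}. To return to $\F$ we smooth the collapsing map, in the spirit of the smoothing theorem of \cite{BM}.

Second, we observe that for Lipschitz plane fields the spreading step is governed by a linear inequality. Its solutions form a convex set, so parameters cost nothing.

Third, and this is the main difficulty, the holonomy of every curve in a leaf may oscillate infinitely often near that leaf. Contact zones must then be rebuilt at smaller and smaller scales without ever being switched off. We do this with two handles, each of which supports the contact zone while the other is being changed. A torus has only one handle, and there the process really does fail. The same contrast between genus one and higher genus appears in the classification of tight contact structures on thickened surfaces \cite{HKM} and in \cite{V}, but we use no classification results.

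\section{An overview}\label{overview}

Throughout, $M$ is a closed, connected, oriented Riemannian 3-manifold, and foliations are cooriented and $C^{1,0}$.

\begin{definition}
A minimal set $X$ {\sl has no holonomy} if the holonomy of each loop in a leaf of $X$ fixes all nearby points of $X$. It is {\sl planar} if, in addition, all of its leaves have genus zero.
\end{definition}

By Proposition~\ref{planar}, a planar minimal set is a sphere, or consists entirely of planes, or consists entirely of annuli. Our main result is the following.

\medskip
\noindent{\bf Theorem~\ref{main}.} {\it If $\F$ has finitely many torus leaves and no planar minimal set, then $\F$ has a positive and a negative contact deformation.}
\medskip

The hypotheses are easy to check in two important cases.

\medskip
\noindent{\bf Corollary~\ref{cases}.} {\it A foliation $\F$ has contact deformations of both signs if either
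\begin{enumerate}
\item $\F$ is Reebless, $M\ne S^1\times S^2$, and $\pi_1(M)$ contains no $\Z^2$; or
\item $\F$ is $C^2$, has finitely many torus leaves, and is not a foliation by spheres, by planes, or by annuli.
\end{enumerate}}
\medskip

In particular, every taut foliation of a hyperbolic 3-manifold can be deformed. When $\F$ is transverse to a volume preserving flow, the $\xi_t$ are weakly symplectically fillable and universally tight, by \cite[Theorem 2.2]{KR1} and Gray's theorem.

{\sl Monotone equivalence} is the equivalence relation on foliations generated by homeomorphism and Denjoy blowup. Up to this relation, we determine exactly which foliations can be deformed.

\medskip
\noindent{\bf Theorem~\ref{iff}.} {\it The following are equivalent.
\begin{enumerate}
\item $\F$ has no torus leaf and no planar minimal set.
\item Every foliation monotone equivalent to $\F$ has a positive contact deformation.
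\item Every foliation monotone equivalent to $\F$ has a negative contact deformation.
\end{enumerate}}
\medskip

There can be no topological criterion for a single $C^{1,0}$-foliation: Example~\ref{phantom} gives two homeomorphic foliations of which only one can be deformed. For more regular foliations the following remains open, in the cases not covered by Theorem~\ref{main}.

\begin{question}
Which individual Lipschitz foliations with infinitely many torus leaves, or with a planar minimal set of annuli, have contact deformations?
\end{question}

After recalling some facts in \S\ref{basics}, we reduce to Lipschitz foliations in \S\ref{models} and prove the parametric spreading result in \S\ref{spreading}. Contact zones are built near attracting curves in \S\ref{shearing} and near surfaces of genus at least two in \S\ref{handles}. These are assembled in \S\ref{construction}. Planar minimal sets are described in \S\ref{planarsection}, and the obstructions are in \S\ref{obstructions}.

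\section{Foliation basics}\label{basics}

Fix a smooth vector field $Z$ positively transverse to $\F$, with flow $\Phi$. All foliations and plane fields that we construct are positively transverse to $Z$. In {\sl flow coordinates} $(x,z)\in\R^2\times\R$ we have $Z=\partial_z$, and leaves are locally graphs of $C^1$ functions of $x$.

\begin{definition}
A map $\pi\colon M\to M$ is {\sl vertical} if $\pi(p)=\Phi_{u(p)}(p)$ for a continuous function $u$ such that $s\mapsto s+u(\Phi_s(p))$ is nondecreasing for every $p$. A foliation $\G$ {\sl collapses} to $\F$ if some vertical map sends each leaf of $\G$ into a leaf of $\F$.
\end{definition}

Vertical maps are closed under composition, and vertical homeomorphisms under inversion.

\begin{thm}[Denjoy blowup; \cite{D}, {\cite[Theorem 7.3]{KR3}}]\label{denjoy}
Let $L_i$ be countably many leaves of $\F$, each with a homomorphism $\pi_1(L_i)\to\Homeo_+[0,1]$. There is a foliation that collapses to $\F$ by a map which is one-to-one over the complement of $\bigcup L_i$, such that the preimage of $L_i$ is a product $L_i\times[0,1]$ foliated with the given holonomy.
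\end{thm}

We also use the following results, due to Haefliger, Novikov, Solodov, Gabai, Imanishi and others. The first half of (1) is \cite[Theorem 6.1.1]{CC}. The rest can be found, for $C^{1,0}$-foliations, in \cite[\S2]{B}.

\begin{thm}\label{facts}\
\begin{enumerate}
\item The union of the compact leaves is closed, and there are only finitely many other minimal sets.
\item A vanishing cycle lies on a torus leaf. If $\F$ is Reebless, then leaves are $\pi_1$-injective and closed transversals are essential.
\item If some minimal set consists of planes, then $M=T^3$ and $\F$ is monotone equivalent to a linear foliation by planes.
\item If a simple closed curve in a leaf $L$ does not bound a disk in $L$, then some homomorphism $\pi_1(L)\to\Homeo_+[0,1]$ sends it to a map with no interior fixed point.
\end{enumerate}
\end{thm}

\begin{definition}
A {\sl patch} is a smoothly embedded product $S\times W\subset M$, where $S$ is a compact connected surface, $W$ is an open interval, and each $\{x\}\times W$ is a positively oriented flow segment. A {\sl sheet} is a graph over $S$ that lies in a leaf.
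\end{definition}

We identify $W$ with the fiber over a base point $*\in S$, and write $K\subset W$ for the set of points lying on sheets. When $K$ is compact and nonempty, its convex hull is denoted by $\hat K$, and the region between the extreme sheets is the {\sl stack}. The holonomy of each loop in $S$ is then defined near $\hat K$.

Any compact connected subsurface of a leaf is, after a slight adjustment of its boundary, a sheet of a patch. If $S$ is closed, a compact leaf passing close enough to a sheet is itself a sheet, since otherwise iterating the holonomy would show that it meets a compact transversal infinitely often.

\section{Lipschitz models}\label{models}

Call a foliation {\sl Lipschitz} if its tangent plane field is Lipschitz.

\begin{prop}\label{model}
Every foliation is carried to a Lipschitz foliation by a vertical homeomorphism.
\end{prop}

\begin{proof}
Cover $M$ by the interiors of finitely many flow boxes, and let $T$ be the disjoint union of one vertical segment from each. Choose a finite symmetric set $\Gamma$ of homeomorphisms between subintervals of $T$ such that every change of transverse coordinate is locally an element of $\Gamma$. Following \cite{DKN}, set
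$$\mu=\sum_\omega (2|\Gamma|)^{-|\omega|}\,\omega_*(\mathrm{Leb}),$$
where $\omega$ runs over all words in $\Gamma$, including the empty word, and Lebesgue measure is restricted to the domain of $\omega$. This measure is finite, has no atoms, has full support, and satisfies $\gamma_*\mu\le 2|\Gamma|\mu$ for $\gamma\in\Gamma$. It therefore defines transverse coordinates $\zeta$ whose transition maps are locally bi-Lipschitz. We carry these coordinates along under vertical homeomorphisms.

In flow coordinates the leaves are graphs $z=f(x,\zeta)$, with $f$ and $\nabla_xf$ continuous. Call a point {\sl good} if, near it, $f$ and $\nabla_x f$ are Lipschitz and the difference quotients of $f$ in $\zeta$ are bounded below by a positive constant. This does not depend on the coordinates, and the plane field is Lipschitz near a good point.

Suppose every point of a compact set $C$ is good, and let $\Delta\times[\zeta_0,\zeta_k]$ be one of the boxes. Choose a fine partition $\zeta_0<\zeta_1<\dots<\zeta_k$. For $0<j<k$, let $\tilde f(\cdot,\zeta_j)$ be a smooth approximation to $f(\cdot,\zeta_j)$, close enough that the graphs remain disjoint. Let $\tilde f=f$ at $\zeta_0$ and $\zeta_k$, and interpolate linearly in $\zeta$. Replace $f$ by
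$$(1-\chi(x))f+\chi(x)\tilde f,$$
where $\chi$ is a bump function on $\Delta$. This changes the foliation by a vertical homeomorphism. Points with $\chi=1$ nearby and $\zeta_1<\zeta<\zeta_{k-1}$ become good.

Points of $C$ remain good. This is clear except in the first and last layers. If the partition is fine and $(x,\zeta)\in C$ lies in the first layer, then $(x,\zeta_0)$ was good, so $\tilde f$ is good at $(x,\zeta)$. The last layer is similar. Treating the boxes in turn makes every point good.
\end{proof}

\begin{remark}\label{smoothbox}
One more application of the inductive step, with $k=3$, makes a Lipschitz foliation smooth on as much of a given flow box as we like, and keeps it Lipschitz.
\end{remark}

\begin{prop}\label{transfer}
Suppose a Lipschitz foliation $\G$ collapses to $\F$. If $\G$ has a positive contact deformation, then so does $\F$.
\end{prop}

\begin{proof}
Let $\pi(p)=\Phi_{u(p)}(p)$ be the collapsing map, and let $Y$ be a local Lipschitz vector field tangent to $\G$. Since $\pi$ takes leaves to leaves, $u$ is $C^1$ along the leaves of $\G$. Its derivative $Yu$ is determined by the condition
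\begin{equation}\label{tangent}
d\Phi_{u(p)}(Y)+(Yu)Z\in T_{\pi(p)}\F,
\end{equation}
so $Yu$ is continuous.

Let $u_\delta$ be obtained by convolving $u$ with a mollifier $\varphi_\delta$ in finitely many flow charts and combining the results with a partition of unity. The terms that involve derivatives of the partition of unity tend to zero uniformly with $\delta$. Since $z+u$ is nondecreasing in $z$, it follows that $Zu_\delta\ge -1-o(1)$.

We claim that $Yu_\delta\to Yu$ uniformly. This is Friedrichs' lemma. In a chart, the value of $Y(u*\varphi_\delta)-(Yu)*\varphi_\delta$ at $p$ is the integral of $u(q)$ against
$$(Y(p)-Y(q))\cdot\nabla\varphi_\delta(p-q)+(\operatorname{div}Y)(q)\,\varphi_\delta(p-q).$$
This kernel is supported within $\delta$ of $p$, has integral zero, and has bounded $L^1$ norm because $Y$ is Lipschitz. The claim follows from the uniform continuity of $u$.

Put $v_\delta=(1-\epsilon(\delta))u_\delta$, where $\epsilon(\delta)$ is smooth and tends to zero so slowly that $1+Zv_\delta>0$ for small $\delta$. Then $\psi_\delta(p)=\Phi_{v_\delta(p)}(p)$ is a local diffeomorphism homotopic to the identity, and hence a diffeomorphism. Moreover $\psi_\delta\to\pi$, and $d\psi_\delta(Y)$ converges uniformly to the vector in \eqref{tangent}. Thus $(\psi_\delta)_*T\G\to T\F$ uniformly. If $\xi_s$ is a deformation of $\G$, then $(\psi_t)_*\xi_{s(t)}$ is a deformation of $\F$ for any sufficiently small smooth function $s(t)>0$.
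\end{proof}

\section{Transitive Lipschitz confoliations}\label{spreading}

\begin{definition}
A {\sl Lipschitz family of confoliations} is a family $\eta_t=\ker\alpha_t$, $0<t\le1$, where $\alpha_t(Z)=1$, the form $\alpha_t(p)$ is continuous in $(t,p)$, it is Lipschitz in $p$ with constant locally bounded in $t$, and $\alpha_t\wedge d\alpha_t\ge0$ almost everywhere.

The {\sl contact set} $\mathcal C\subset(0,1]\times M$ is the open set of points having a neighborhood on which $\alpha_t\wedge d\alpha_t$ is bounded below, almost everywhere, by a positive constant. Its slices are written $\mathcal C_t$. The family is {\sl transitive} if, for each $t$, every point is joined to $\mathcal C_t$ by a piecewise $C^1$ path tangent to $\eta_t$.
\end{definition}

The next result is a parametric Lipschitz version of \cite[Proposition 2.8.1]{ET}.

\begin{prop}\label{transitive}
Given a transitive Lipschitz family of confoliations $\eta_t$, there is a smooth family of positive contact structures $\xi_t$, $0<t\le 1$, with $\xi_t$ within distance $t$ of $\eta_t$.
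\end{prop}

\begin{proof}
Choose a continuous function $C(t)$ such that $|\beta\wedge d\alpha_t|\le C(t)|\beta|$ for all 1-forms $\beta$, and put
$$q_t(\beta)=*(\alpha_t\wedge d\beta)-C(t)|\beta|.$$
This expression is superadditive and positively homogeneous in $\beta$.

We first fix $t$ and find $\beta$ with $q_t(\beta)>0$ on $M\setminus\mathcal C_t$. Let $U$ be the union of $\mathcal C_t$ with the set of points $p$ for which some $C^1$ form $\beta$ has $q_t(\beta)\ge0$ on $M\setminus \mathcal C_t$ and $q_t(\beta)>0$ at $p$. This set is open.

Take positively oriented flow coordinates $(x,y,z)$, write $\alpha_t=dz-A\,dx-B\,dy$, and let $Y=\partial_x+A\partial_z$. Then $\alpha_t\wedge d(f\,dy)=(Yf)\,dx\wedge dy\wedge dz$. Suppose an integral curve $(x,0,z_0(x))$ of $Y$ runs from $p$ to a point $p'\in U$. Set
$$\phi=\delta e^{Lx}-y^2-(z-z_0(x))^2,\qquad f=e^{Lx}\max(\phi,0)^2.$$
If $L$ is at least twice the Lipschitz constant of $A$, then $Y\phi\ge0$ wherever $\phi\ge0$. So the $C^1$ function $f$ satisfies $Yf\ge Lf$. Cut $f$ off by an increasing function of $x$ just before $p$, which preserves this inequality, and by a decreasing function of $x$ just after $p'$. For $L$ large and $\delta$ small, $q_t(f\,dy)$ is positive at $p$ and nonnegative outside a small neighborhood of $p'$. If $p'\notin\mathcal C_t$, add a large multiple of a form witnessing that $p'\in U$. We conclude that $p\in U$.

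The same argument applies to the directions $-\partial_x$ and $\pm\partial_y$. Hence the closed set $M\setminus U$ is invariant under tangent lifts of coordinate segments. Any tangent path is a uniform limit of concatenations of such lifts, since $\alpha_t$ is Lipschitz. By transitivity, $U=M$. Adding finitely many of the witnesses and smoothing gives the required $\beta$.

The condition that $q_t(\beta)>0$ on $M\setminus\mathcal C_t$ is open in $t$ and convex in $\beta$. A partition of unity in $t$ therefore gives a smooth family $\beta_t$ satisfying it. For $\alpha'_t=\alpha_t+\epsilon\beta_t$,
$$*(\alpha_t'\wedge d\alpha_t')\ \ge\ *(\alpha_t\wedge d\alpha_t)+\epsilon\, q_t(\beta_t)+\epsilon^2*(\beta_t\wedge d\beta_t).$$
Over a compact range of $t$, the function $q_t(\beta_t)$ has a positive lower bound off a compact subset of $\mathcal C$, and on that subset the first term has a positive lower bound. So if $\epsilon=\epsilon(t)>0$ is small enough, $\alpha_t'\wedge d\alpha_t'$ has a positive lower bound, locally uniformly in $t$.

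Finally, mollify $\alpha'_t$ at scale $\delta$ in finitely many charts and combine by a partition of unity $\chi_i$. A Lipschitz form varies by $O(\delta)$ on a $\delta$-ball and has bounded derivative. Hence the resulting form $\alpha''_t$ satisfies
$$\alpha''_t\wedge d\alpha''_t=\sum\chi_i\,\big((\alpha'_t\wedge d\alpha'_t)*\varphi_\delta\big)+O(\delta).$$
For small $\delta=\delta(t)$ these are contact forms, depending continuously on $t$ in the $C^1$ topology. They can be approximated by a family that is smooth in $t$.
\end{proof}

\section{Shearing and attracting holonomy}\label{shearing}

Let $\G$ be a Lipschitz foliation, and let $S\times W$ be a patch for which $K$ is compact and nonempty. Choose a disk $D$ in the interior of $S$, with polar coordinates $(r,\vartheta)$, and place the base point $*$ on $\partial D$ at $\vartheta=0$. After applying Remark~\ref{smoothbox} and changing the coordinate $z$, we may assume that $T\G=\ker dz$ over a neighborhood of $D$, at all heights near the stack. We always make this adjustment.

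\begin{definition}
The patch is a {\sl source} if there are a compact neighborhood $\Omega$ of the stack in the patch and a Lipschitz family of confoliations $\eta_t$ such that
\begin{enumerate}
\item $\eta_t=T\G$ outside a compact subset of the interior of $\Omega$;
\item $\eta_t\to T\G$ uniformly as $t\to0$; and
\item every point of $\Omega$ is joined to $\mathcal C_t$ by a path in the patch tangent to $\eta_t$.
\end{enumerate}
\end{definition}

Let $\Hh$ be the group of compactly supported bi-Lipschitz homeomorphisms of $\R$, with the uniform topology. A {\sl path} in $\Hh$ is required to be continuous, to have support in a fixed compact set, and to have locally bounded bi-Lipschitz constants. Holonomy maps, which are defined near $\hat K$, are extended to elements of $\Hh$.

Let $e$ be an arc in the interior of $S$ that meets $D$ exactly in its endpoints and misses $*$. Over a thin rectangle around $e$, the leaves near the stack are graphs $z=f(x,\zeta)$. Let $\chi$ be a smooth function on the rectangle that is $0$ near one long side, is $1$ near the other, and depends only on $\vartheta$ near $D$. For $g\in\Hh$ supported near $\hat K$, to {\sl shear along $e$ by $g$} is to replace these graphs by
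$$z=(1-\chi(x))f(x,\zeta)+\chi(x)f(x,g(\zeta)).$$
The result is a Lipschitz foliation over the complement of the interior of $D$. The holonomy of a path that crosses $e$ acquires the factor $g$, and the plane field tends to $T\G$ as $g\to\id$.

The following filling lemma is modeled on the cylinder extension in \cite[\S5]{KR1}.

\begin{lemma}\label{fill}
Shear along finitely many disjoint arcs by paths $g_{j,t}$, $0<t\le1$, that tend to the identity as $t\to0$. Suppose the resulting clockwise holonomy $\kappa_t$ around $\partial D$ satisfies $\kappa_t\ge\id$. Then the sheared foliations extend over $D$ to a Lipschitz family of confoliations tending to $T\G$. Every point $(*,z)$ with $\kappa_t(z)>z$ is joined to $\mathcal C_t$ by a tangent path.
\end{lemma}

\begin{proof}
Suppress $t$. Near $\partial D$ the leaves are graphs $z=v(\vartheta,\zeta)$, $0\le\vartheta\le2\pi$, with $v=\zeta$ near $\vartheta=0$ and $v=\kappa^{-1}(\zeta)$ near $\vartheta=2\pi$. Let $\lambda(\vartheta)$ increase from $0$ to $1$ and be constant near the ends, and put
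$$v'(\vartheta,\zeta)=\zeta+\lambda(\vartheta)(\kappa^{-1}(\zeta)-\zeta).$$
Foliate a collar of $\partial D$ by convex combinations of $v$ and $v'$, with a coefficient depending on $r$. On the inner edge of the collar the plane field is $\ker(dz+b\,d\vartheta)$, where $b(\vartheta,z)\ge0$ is Lipschitz.

On the remaining disk use $\alpha=dz+\nu(r)b\,d\vartheta$, where $\nu$ increases from $0$ near the center to $1$ near the edge. Then $\alpha\wedge d\alpha=\nu' b\,dr\wedge d\vartheta\wedge dz\ge0$. If $\kappa(\zeta)>\zeta$, then $b>0$ somewhere on the graph of $v'(\cdot,\zeta)$, and a radial segment leads from there to the contact set. All of the formulas depend continuously on the shears, and all slopes tend to zero with them.
\end{proof}

For a bounded open interval $J$, let $g_J^s$ denote the flow of $\dot x=x(1-x)$ on $(0,1)$, moved to $J$ by an increasing affine map and extended by the identity. Call an interval $I=(u,v)$ {\sl admissible} for $w\in\Hh$ if $w-\id$ has opposite nonzero signs at $u$ and $v$. One of $I$ and $w(I)$ then contains the closure of the other.

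\begin{lemma}\label{steep}
Let $I$ be admissible for $w$. There are flows $g^r$ and $\bar g^r$, supported in $I\cap w^{-1}(I)$ and $I\cap w(I)$ respectively and depending continuously on $(w,I)$, such that
$$k^r=g^rwg^{-r}w^{-1}\qquad\text{and}\qquad\bar k^r=w^{-1}\bar g^rw\bar g^{-r}$$
are supported in $I$ and have the following property. Given a compact set $I_0\subset I$, there is an $r_0$, locally uniform in $(w,I,I_0)$, such that for $r\ge r_0$ and all $\chi,\chi'\in\Hh$ supported in $I_0$,
$$\chi k^r\chi'\ge\id\quad\text{and}\quad\chi\bar k^r\chi'\ge\id,$$
with strict inequality on $I$.
\end{lemma}

\begin{proof}
Let $g^r=g_J^{\pm r}$ with $J=I\cap w^{-1}(I)$. Then $k^r$ is the product of the flows $g^r$ and $wg^{-r}w^{-1}$. One of these moves exactly the points of $I$, and the other has compact support in $I$. Choose the sign so that the first, call it $\phi^r$, moves points up.

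Let $I_1\subset I$ be a compact interval containing $I_0$ and the support of the second flow. For large $r$ we have $\phi^r(\min I_1)>\max I_1$, which is an open condition. Now $\chi k^r\chi'=\chi_1\phi^r\chi_2$ with $\chi_1,\chi_2$ supported in $I_1$. This map sends points of $I_1$ above $I_1$. It sends a point $x$ below $I_1$ either to $\phi^r(x)$ or into $I_1$, and it agrees with $\phi^r$ above $I_1$. The inequality follows. The argument for $\bar k^r$ is the same, with $J=I\cap w(I)$.
\end{proof}

\begin{prop}\label{attracting}
Suppose $S$ is an annulus, $K=\{0\}$, and the holonomy of the core is attracting on both sides of $0$ or repelling on both sides. Then the patch is a source.
\end{prop}

\begin{proof}
Let $e$ be an arc parallel to the core. After a shear by $g$ along $e$, the clockwise holonomy around $\partial D$ is $ghg^{-1}h^{-1}$, where $h$ is the holonomy of a suitably oriented core loop that misses $e$. For small $t$, the interval $I_t=(-t,t)$ is admissible for $h$. Take $g=g^{r(t)}$ from Lemma~\ref{steep}, with $r(t)$ continuous and large. Then $\kappa_t\ge\id$, strictly on $I_t$, and $g\to\id$ because its support shrinks. Apply Lemma~\ref{fill}. Every point near the stack is joined by a tangent path to the fiber over $*$, and iterating $h^{\pm1}$ carries it into $I_t$.
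\end{proof}

\section{Leaves with two handles}\label{handles}

Now suppose that $S$ has genus $m\ge2$ and at most one boundary component. Choose standard loops $a_1,b_1,\dots,a_m,b_m$ at $*$ in the complement of the interior of $D$. Let $F$ be the free group on these letters, viewed as the fundamental group of a surface of genus $m$ with boundary
$$R=[a_1,b_1]\cdots[a_m,b_m],\qquad [a,b]=aba^{-1}b^{-1}.$$
A {\sl marking} is the image of the given basis under a diffeomorphism of that surface fixing the boundary. The word $R$ has the same expression in every marking.

A {\sl tuple} is a homomorphism $\sigma\colon F\to\Hh$, written $\omega\mapsto\omega^\sigma$; we drop the superscript when the tuple is clear. Distances and paths of tuples are defined using the original generators. Set
$$\kappa(\sigma,\tau)=R^\sigma(R^\tau)^{-1}.$$
Let $\rho$ be the tuple given by the holonomy of $\G$. Shrinking $W$, we may assume that $K$ is the set of its common fixed points in $W$.

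\begin{definition}\label{prepared}
A point $c\in K$ is a {\sl center} if, near $c$, each generator $x$ acts as $h^{\theta(x)}$. Here $\theta$ is the algebraic intersection number with a nonseparating simple closed curve, and $h-\id$ vanishes only at $c$ and changes sign there. A {\sl piece} is a set $K\cap[p,p']$, with $p,p'\in K$, that is open in $K$.

The patch is {\sl prepared} if the centers are dense in $K$, and every infinite piece contains four centers that are consecutive in $K$, have the same $\theta$, and are alternately attracting and repelling for $h$.
\end{definition}

The goal of this section is the following result.

\begin{prop}\label{twohandles}
A prepared patch is a source.
\end{prop}

Fix a small neighborhood $W_2$ of $\hat K$. Choose a compact interval $W_1$, with $\hat K$ in its interior, so small that the words of length at most $\ell_0$ carry $W_1$ into the interior of $W_2$. The constant $\ell_0$ depends only on $m$ and is specified in the proof of Lemma~\ref{operator}. Fix also a compact neighborhood $W_0$ of $\hat K$ in the interior of $W_1$.

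Let $\Pp$ be the set of tuples $\sigma$ whose generators agree with those of $\rho$ outside $W_2$, and for which $\kappa(\sigma,\rho)\ge\id$, with strict inequality on $W_1$. We will construct a path in $\Pp$ that converges to $\rho$.

\subsection{Cells}

Given a marking, write $R=w_1w_2w_3$, where
$$w_1=a_1b_1a_1^{-1},\qquad w_2=b_1^{-1}a_2b_2a_2^{-1}b_1,\qquad w_3=b_1^{-1}b_2^{-1}[a_3,b_3]\cdots[a_m,b_m].$$
Replacing $a_1$ by $g_1a_1$ and $a_2$ by $b_1g_2b_1^{-1}a_2$ conjugates $w_1$ by $g_1$ and $w_2$ by $g_2$, and leaves $w_3$ unchanged.

Suppose $I_1$ is admissible for $w_1$. To {\sl turn on handle $1$ over $I_1$ with strength $r$} is to take $g_1=\bar g^r$ from Lemma~\ref{steep}. Similarly, we turn on handle $2$ over an interval $I_2$ admissible for $w_2$ by taking $g_2=g^r$. With both handles on, $R$ becomes
\begin{equation}\label{both}
w_1\,k_1k_2\,w_2w_3,
\end{equation}
where $k_i$ is the corresponding map from Lemma~\ref{steep}, supported in $I_i$. Write $\tau\langle i,I,r\rangle$ for the tuple obtained from $\tau$ by turning on handle $i$ alone.

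We often use the following observation. Fix a piece $K\cap[p,p']$, a neighborhood $N$ of $[p,p']$, and finitely many elements of $F$. Suppose $\tau$ is close to $\rho$, and alter the generators of some marking within a small enough neighborhood of $[p,p']$. Since $\rho$ fixes $p$ and $p'$, the chosen elements are then altered only on $N$. Each of them changes by at most the length of its image of $N$, which is about $p'-p$ when $N$ is small. We say that such an alteration is {\sl confined} to $N$. The finite set always includes $R$, and the generators, their inverses, and the words $w_1,w_2$ of all markings in use. Alterations confined to small neighborhoods of different pieces do not affect one another.

A marking is {\sl adapted} to a center $c$ if $\theta(b_1)=\pm1$ and $\theta$ vanishes on its other generators. Near $c$ we then have $w_1^\rho=h^{\pm1}$ and $w_2^\rho=\id$.

\begin{definition}
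A {\sl cell} consists of a piece $Q=K\cap[p,p']$, a marking, and an interval $I\supset[p,p']$ admissible for $w_1^\rho$, with the following property. One of $p,p'$, called the {\sl anchor}, is a center to which the marking is adapted, and $w_1^\rho$ has no fixed point between the anchor and the adjacent end of $I$.
\end{definition}

\begin{lemma}\label{cells}
For any $\epsilon>0$, the set $K$ can be partitioned into pieces of diameter less than $\epsilon$, each of which, with a suitable marking, belongs to cells with $I$ arbitrarily close to $[p,p']$. Finitely many given centers, with given adapted markings, can be required to occur as one-point pieces.
\end{lemma}

\begin{proof}
Centers are isolated and dense in $K$, so $K$ is totally disconnected. Partition it into small pieces, with the given centers among them. A single center, with any adapted marking, belongs to cells as required. A finite piece splits into single centers.

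Let $K\cap[p,p']$ be infinite, and let $c_1<c_2<c_3<c_4$ be centers in it as in Definition~\ref{prepared}. Let $a$ be the curve defining their $\theta$. Every simple closed curve that meets $a$ once is conjugate to $b_1^{\pm1}$ in some adapted marking. These curves normally generate $F$: starting from one of them, one obtains others by twisting along $a$, and by forming band sums with the curves of the remaining handles.

Since $p$ is isolated from below in $K$, the group $\rho(F)$ has nontrivial germ on the lower side of $p$. So for some adapted marking, $w_1^\rho-\id$ takes a fixed nonzero sign at points arbitrarily close to $p$ from below. It has the opposite sign just above one of $c_1,c_2$. Calling that center $c$, we use the piece $K\cap[p,c]$. In the same way we use $K\cap[c',p']$ with $c'=c_3$ or $c_4$. The remaining centers become one-point pieces.
\end{proof}

\subsection{Approximation at one scale}

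Each generator $e$ of a marking occurs in $R$ in the form $R=PeP'e^{-1}P''$. Put $w_e=PeP'e^{-1}P^{-1}$. Replacing $e$ by $P^{-1}gPe$ multiplies $R$ on the left by $gw_eg^{-1}w_e^{-1}$; we call this a {\sl move along $e$}. Note that $w_{a_1}=w_1$. The elements $w_{a_1}$ and $w_{b_1}$ are the conjugates of $b_1$ and $a_1^{-1}$ by $a_1b_1$, so they generate $\langle a_1,b_1\rangle$. Inductively, the $w_e$ generate $F$.

\begin{lemma}\label{step}
Suppose $\kappa=\kappa(\sigma,\tau)\ge\id$, and let $O=\{\kappa>\id\}$. Let $V$ be a bounded open interval such that $w_e^\sigma$ or its inverse maps $\overline V$ into $O$. Then there is a path of moves along $e$, starting at $\sigma$, after each sufficiently small nontrivial one of which $\kappa\ge\id$, with strict inequality on $O\cup V$. The smallness required is locally uniform in $(\sigma,\tau)$.
\end{lemma}

\begin{proof}
Take $g=g_V^s$ in the first case, and $g=w_e^{-1}g_V^{-s}w_e$ in the second, with $s>0$ small. Either way, $\kappa$ is multiplied on the left by a product of $g_V^s$ and a small homeomorphism supported in a compact subset of $O$. On that subset $\id-\kappa^{-1}$ has a positive lower bound, which absorbs the small factor.
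\end{proof}

\begin{lemma}\label{operator}
Fix finitely many centers $c$, each with an adapted marking. They have neighborhoods $N_c$ such that, for every $\epsilon>0$, there are finitely many cells whose pieces partition $K$, a neighborhood $\mathcal N$ of $\rho$, a constant $\delta>0$, and paths $E^s\tau$, $0\le s\le2$, starting at $\tau\in\mathcal N$ and depending continuously on it, with the following properties.
\begin{enumerate}
\item $E^s\tau$ is within $\epsilon$ of $\rho$ and agrees with $\tau$ outside $W_2$.
\item $E^1\tau$ is obtained from $\tau$ by turning on handle $1$ in every cell, with a fixed strength $r$. Each $\bar k^{r'}$ with $r'\ge r$ is at least the identity.
\item $\kappa(E^s\tau,\tau)\ge\id$ outside $W_0$ for all $s$, and everywhere for $s\ge1$.
\item $\kappa(E^2\tau,\tau)\ge\id+\delta$ on $W_1$.
\item For the tuple $E^2\rho$, in the marking of $c$, we have $w_2=\id$ on $N_c$.
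\end{enumerate}
\end{lemma}

\begin{proof}
Write each original generator as a word in the corresponding $w_e$. If Lemma~\ref{step} is applied successively along such a word, the generators are altered only at points within $\ell_0$ generator steps of its starting point, for a constant $\ell_0$ depending only on $m$. This is the constant used to choose $W_1$. Likewise, the words $w_2$ of the given markings are altered only within some fixed number $\ell$ of steps.

For each given $c$, choose a small compact interval $N_c^+\subset W_1$ around $c$ that contains no other point of $K$ and on which the description in Definition~\ref{prepared} holds. Choose $N_c$ so that the words of length at most $\ell$ carry its closure into the interior of $N_c^+$.

We may assume $\epsilon$ is small. Apply Lemma~\ref{cells} to get small pieces $Q$, with the given centers among them. Choose very small neighborhoods $N_Q$ of their convex hulls, and then cells such that alterations near $\overline I$ are confined to $N_Q$. Choose $r$ large, using Lemma~\ref{steep}, for all $\tau$ near $\rho$. For $s\le1$, define $E^s$ by turning on handle $1$ in every cell with strength $sr$. By \eqref{both}, $\kappa(E^s\tau,\tau)$ is supported in the union $O$ of the intervals $w_1(I)$, which satisfies $K\subset O\subset W_0$. For $s=1$ it is at least the identity, strictly on $O$.

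Let $\sigma=E^1\rho$. We claim that every point of $W_1$ is joined to $O$ by a chain of steps, each given by a generator of one of the markings, or its inverse, acting by $\sigma$. Use the original generators outside the $N_Q$, and the marking of $Q$ inside $N_Q$. These act as they do under $\rho$, except for steps of $a_1^{\pm1}$ that begin or end in $O$. Since $\rho$ has no common fixed point in $W\setminus K$, the steps can be chosen to move monotonically toward $K$, and they reach $O$ in finite time. This proves the claim. For a point of $N_c^+$ we use instead the iterates of $w_1^{\pm1}$ in the marking of $c$. For any other point we stop the chain as soon as it enters some $N_c^+$.

Write each step in terms of the $w_e$ of its marking. By compactness, finitely many chains, slightly thickened, serve for all of $W_1$. Apply Lemma~\ref{step} along each of them in reverse, treating the $N_c^+$ first. Take every move so small that the remaining chains still work. This defines $E^s$ for $1\le s\le2$. Only finitely many open conditions have been used, so the same moves work for all $\tau$ near $\rho$. This gives (1)--(4).

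The alterations made for $N_c^+$ change only the generator $a_1$ of the marking of $c$, so they do not change $w_2$. Every other alteration changes $w_2$ only near another piece, or within $\ell$ steps of the complement of $N_c^+$. This gives (5).
\end{proof}

\subsection{Passing between scales}

The next lemma is the only place where the second handle is used.

\begin{lemma}\label{sweep}
Consider a cell with interval $I=(u,v)$, and a tuple $\tau\in\Pp$ for which alterations near $\overline I$ are confined to a small neighborhood $N_Q$ of the convex hull of its piece. Suppose that $I$ is admissible for $w_1^\tau$, and that the fixed point $c$ of $w_1^\tau$ nearest to one end of $I$ is also fixed by $w_2^\tau$. Then, for all large $r$, the tuple $\tau$ is joined to $\tau\langle1,I,r\rangle$ by a path in $\Pp$ of alterations confined to $N_Q$.
\end{lemma}

\begin{proof}
Since $\kappa(\tau,\rho)>\id$ on $W_1$, every sufficiently small alteration of $\tau$ confined to $N_Q$ lies in $\Pp$. Call such tuples {\sl nearby}. The elements $w_1,w_2,a_1,a_2,a_3,b_3,\dots,a_m,b_m$ form a basis of $F$, so we may perturb $w_1$ and $w_2$ independently. By \eqref{both}, turning on handles in a nearby tuple gives an element of $\Pp$ whenever $k_1k_2\ge\id$. This has two consequences, in which $r$ is always large.

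\smallskip
{\sl Sliding.} If $\tau_s$ is a compact path of nearby tuples and $I_s$ is a path of intervals admissible for $w_i^{\tau_s}$, then $\tau_s\langle i,I_s,r\rangle$ is a path in $\Pp$.

\smallskip
{\sl Switching.} If $J$ is admissible for both $w_1$ and $w_2$ in a nearby tuple $\tau'$, then $\tau'\langle1,J,r\rangle$ and $\tau'\langle2,J,r\rangle$ are joined in $\Pp$. To see this, let $J'$ be a slightly smaller interval with closure in $J$. With handle $1$ on over $J$, raise the strength of handle $2$ over $J'$ from $0$ to $r$. Here $k_1k_2\ge\id$ by Lemma~\ref{steep}, because $k_2$ is supported in $\overline{J'}$. Next shrink the interval of handle $1$ to $J'$ while enlarging that of handle $2$ to $J$. Here $k_1\ge\id$ and $k_2\ge\id$. Finally lower the strength of handle $1$ to $0$, using Lemma~\ref{steep} again.

\smallskip
By symmetry, assume that $c$ is the lowest fixed point of $w_1^\tau$ in $I$. Choose $v_0\in(c,v)$ so close to $c$ that turning on a handle over $(c,v_0)$, with any strength, is a very small alteration. Consider the plane curve
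$$V(y)=(V_1(y),V_2(y))=(w_1(y)-y,\ w_2(y)-y).$$
It is Lipschitz, so its image has measure zero. Add to $w_1$ and $w_2$ small generic multiples of a bump function that equals $1$ on $[v_0,v]$ and vanishes on $(-\infty,c]$. After this, $V(y)\ne0$ for all $y\in[v_0,v]$.

Let $\beta^s$ be the flow $g^s_B$, where $B$ is a small interval around $c$ with closure in $(u,v_0)$. For $y\in[v_0,v]$, define a nearby tuple $\tau_y$ by replacing $w_i$ with $w_i\beta^{-\epsilon V_i(y)}$ for $i=1,2$, where $\epsilon>0$ is small. This does not change $w_i(y)$, and it makes the sign of $w_i(c)-c$ opposite to that of $V_i(y)$. Thus $(c,y)$ is admissible for $w_i^{\tau_y}$ whenever $V_i(y)\ne0$.

Divide $[v_0,v]$ into finitely many closed intervals, on each of which one of $V_1,V_2$ does not vanish, using $V_1$ on the last. Starting from $\tau$, pass through nearby tuples to $\tau_{v_0}$, and turn on the appropriate handle over $(c,v_0)$. Now let $y$ increase from $v_0$ to $v$, sliding within each interval and switching between intervals. We arrive at $\tau_v\langle1,(c,v),r\rangle$.

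For $\tau$, the sign of $w_1-\id$ on $[u,c)$ is opposite to that of $V_1(v)$. The factor $\beta^{-\epsilon V_1(v)}$ moves points in this same direction, so $w_1^{\tau_v}$ has no fixed point in $[u,c]$. We may therefore slide the lower end of the interval from $c$ to $u$. Finally, slide $\tau_v$ back to $\tau$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{twohandles}]
Apply Lemma~\ref{operator} inductively to obtain $E_n^s$, $\mathcal N_n$ and $\delta_n$, with $\epsilon_n\to0$. At stage $n+1$, let the given centers be the anchors of the cells of stage $n$, with their markings, and choose $\epsilon_{n+1}$ very small compared with all the data of stage $n$. Put $\sigma_n=E_n^2\rho\in\Pp$. We join $\sigma_{n+1}$ to $\sigma_n$ in $\Pp$ in three steps.

Consider a cell of stage $n$ with anchor $c$. Since $\sigma_{n+1}$ is very close to $\rho$, the fixed point of $w_1^{\sigma_{n+1}}$ nearest to the anchored end of $I$ lies in $N_c$. By (5), it is fixed by $w_2^{\sigma_{n+1}}$. Apply Lemma~\ref{sweep} to the cells of stage $n$ one at a time, and then use (2) to lower the strengths. This joins $\sigma_{n+1}$ to $E^1_n\sigma_{n+1}$.

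Next follow $E_n^s\sigma_{n+1}$ for $1\le s\le 2$. This path lies in $\Pp$ by (3).

Finally follow $E_n^2\tau_s$, where $\tau_s=E_{n+1}^s\rho$ and $s$ decreases from $2$ to $0$. Here
$$\kappa(E_n^2\tau_s,\rho)=\kappa(E_n^2\tau_s,\tau_s)\,\kappa(\tau_s,\rho).$$
The first factor is at least $\id$ everywhere, and at least $\id+\delta_n$ on $W_1$. The second factor is at least $\id$ outside $W_0$, and is as close to $\id$ as we wish. So this path also lies in $\Pp$, and it ends at $\sigma_n$.

By confinement and (1), these paths lie in neighborhoods of $\rho$ that shrink as $n\to\infty$. Their concatenation is a path $\sigma_t\in\Pp$, $0<t\le1$, converging to $\rho$.

Choose disjoint arcs dual to the loops $a_i,b_i$, each crossing its own loop once and missing the others. Shear along them so as to change the holonomy of the loops from $\rho$ to $\sigma_t$. We may choose the loops so that the clockwise boundary of $D$ is $R$, followed, if $\partial S\ne\emptyset$, by a boundary parallel loop that misses the arcs. Its holonomy is trivial for $\G$, so after shearing it is $\kappa(\sigma_t,\rho)$. Lemma~\ref{fill} now gives a Lipschitz family of confoliations in which every point of $W_1$ is joined to the contact set.

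Every point near the stack is joined by a tangent path to the fiber over $*$. For small $t$, the tuple $\sigma_t$ has no common fixed point in a fixed compact neighborhood of $\hat K$ outside the interior of $W_1$, and no generator moves a point from one side of $W_1$ to the other. So the generators carry every such point into $W_1$.
\end{proof}

\section{The construction of $\xi_t$}\label{construction}

\begin{thm}\label{main}
If $\F$ has finitely many torus leaves and no planar minimal set, then $\F$ has a positive and a negative contact deformation.
\end{thm}

\begin{proof}
By reversing the orientation of $M$, it is enough to find a positive deformation. We blow up $\F$ so that each minimal set acquires a source. By Theorem~\ref{facts}(1), the noncompact-leaf minimal sets are finite in number, and they have disjoint neighborhoods that miss all compact leaves. We work in these neighborhoods. Fix a homeomorphism $h_0$ of $[0,1]$ whose interior fixed points form a bi-infinite sequence accumulating only at $0$ and $1$, with $h_0-\id$ changing sign at each.

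\smallskip
{\sl (i) A minimal set $X$, not a compact leaf, that has holonomy.} The fundamental group of a leaf is generated by simple closed curves. So some simple closed curve has holonomy $h$ that moves points $x\in X$ arbitrarily near it. Iterating $h^{\pm1}$, such a point converges to a fixed point in $X$. We obtain a simple closed curve $\gamma$, in a leaf $L$ of $X$, whose holonomy is contracting on one side, on an interval whose interior meets $X$. Blow up $L$, using Theorem~\ref{facts}(4), so that the copy of $\gamma$ on that side of $L\times[0,1]$ is attracting from both sides.

\smallskip
{\sl (ii) A minimal set $X$, not a compact leaf, with no holonomy.} Since $X$ is not planar, some leaf $L$ contains a one-holed torus. This lifts to all nearby leaves of $X$, and $L$ is recurrent, so $L$ has genus at least two. Take a patch $S\times W$ with a sheet in $L$, where $S$ has genus two and one boundary component. Fix a nonseparating simple closed curve $a\subset S$, and consider the sheets over a compact neighborhood of the given one.

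Blow up the leaves that contain a countable dense set of these sheets. On such a leaf, insert the holonomy $\omega\mapsto h_0^{\theta(\omega)}$. Here $\theta$ is the algebraic intersection number with the union of the copies of $a$ in all such sheets lying in that leaf, taken over all patches of type (ii). This union is locally finite in the leaf.

\smallskip
{\sl (iii) A torus leaf.} Nearby compact leaves would be tori, so there are none. Fix one side, and suppose both members $a,b$ of a basis of $\pi_1(T^2)$ had fixed points arbitrarily near the leaf on that side. Iterating $b^{\pm1}$ on a fixed point of $a$, toward a fixed point of $b$, would give a common fixed point, and hence a nearby torus leaf. So at most one of $a$, $b$, $ab$ has such fixed points on each side, and one of the three, say $\gamma$, has none on either side.

If $\gamma$ is attracting or repelling, do nothing. If it is semistable, blow up the torus, and insert holonomy for which $\gamma$ moves every interior point in the direction opposite to the one in which it moves points outside. Each of the two resulting torus leaves then has an attracting or repelling curve.

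\smallskip
{\sl (iv) Compact leaves of genus at least two.} Blow up a countable dense set of them. On each, insert the holonomy $\omega\mapsto h_0^{\theta(\omega)}$, where $\theta$ is the intersection number with a nonseparating simple closed curve.

\smallskip
There are no sphere leaves. The four cases prescribe different leaves, so Theorem~\ref{denjoy} performs all the blowups at once. By Proposition~\ref{model} we obtain a Lipschitz foliation $\G$ and a map $\pi$ collapsing it to $\F$.

We now choose finitely many disjoint patches for $\G$. In cases (i) and (iii), take thin annular patches about the attracting or repelling curves. In cases (ii) and (iv), the interior fixed points of the inserted copies of $h_0$ are centers. They are dense among the sheets, so the sheets form a totally disconnected set. An infinite piece contains infinitely many centers, and hence contains four consecutive ones from a single copy of $h_0$. In case (ii) we may therefore take a prepared patch whose stack contains the whole preimage of the original sheet. In case (iv), the compact leaves of genus at least two form a compact set, which is covered by finitely many disjoint prepared patches.

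By Propositions~\ref{attracting} and \ref{twohandles}, all of these patches are sources. Combining them gives a Lipschitz family of confoliations $\eta_t\to T\G$.

Every leaf $\Lambda$ of $\G$ meets one of the sets $\Omega$. Indeed, the closure of $\pi(\Lambda)$ contains a minimal set $X$ of $\F$. If $X$ is a compact leaf, then the closure of $\Lambda$ contains a compact leaf of $\G$. If $X$ is of type (i), then $\Lambda$ crosses the contracting interval and accumulates on the attracting curve. If $X$ is of type (ii), then $\Lambda$ accumulates on the preimage of the original sheet.

Thus from any point of $M$ we can follow a leaf of $\G$ until it first meets some $\Omega$, and continue from there to the contact set. So $\eta_t$ is transitive. Proposition~\ref{transitive} gives a positive contact deformation of $\G$, and Proposition~\ref{transfer} gives one of $\F$.
\end{proof}

\section{Planar minimal sets}\label{planarsection}

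The proof of the next result follows arguments of Sacksteder \cite{S} and Plante \cite{P} on invariant measures. We give the details because of the low regularity.

\begin{prop}\label{planar}
A planar minimal set $X$ is a sphere, or consists of planes, or consists of annuli.
\end{prop}

\begin{proof}
Assume $X$ is not a compact leaf. After blowing up one leaf, we may assume it has a complete transversal $T$ that is a Cantor set. Its holonomy is generated by finitely many increasing homeomorphisms $g_i\colon T_i\to T_i'$ between clopen intervals of $T$.

We first show that there is an invariant probability measure. If there is none, the Hahn--Banach theorem gives continuous functions $f_i$ on $T_i$, extended by zero, with $\sum(f_i-f_i\circ g_i^{-1})>0$ on $T$. We may take them to be locally constant and integer valued. Draw $|f_i(x)|$ arrows between $x$ and $g_i(x)$, directed according to the sign of $f_i(x)$. More arrows leave each point than enter it. So the space of arrows, which is a finite disjoint union of clopen intervals, has a locally constant matching $\psi$ that sends each arrow to an arrow leaving its head. This map is injective but not onto.

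A clopen interval $J$ missing the image of $\psi$ has disjoint iterates. The map $\psi$ changes branch across only finitely many gaps, and at most one iterate contains both ends of a given gap. After shrinking $J$, each $\psi^n|_J$ is therefore a holonomy map onto an interval, and the lengths of these intervals tend to zero. By minimality, some holonomy map $f$ sends $J$ into a proper subinterval of itself. The $f$-orbit of a point of $J\setminus f(J)$ converges to a fixed point with nontrivial holonomy in $X$. This is a contradiction.

The invariant measure has full support and no atoms. In the coordinate it defines, which is at most two-to-one on $T$, each $g_i$ is a translation. Hence the leaves of $X$ have polynomial growth.

Next, suppose a simple closed curve $\gamma$ in a leaf of $X$ does not bound a disk. Then neither do its lifts to nearby leaves of $X$. Otherwise there would be a vanishing cycle between $\gamma$ and one of its lifts, and Theorem~\ref{facts}(2) would give compact leaves arbitrarily near $X$. By minimality, either all leaves of $X$ are planes or none is.

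Suppose finally that some leaf has at least three ends. It contains a pair of pants with three noncompact complementary components. By the previous paragraph, the lifts of this pair of pants to nearby leaves of $X$ have the same property. The lifts are disjoint, and by minimality every point of $X$ is within a bounded leafwise distance of one. So each complementary component of a lift contains another lift at bounded distance, which in turn has two complementary components not containing the first. This gives $2^n$ lifts within distance $O(n)$, contradicting polynomial growth.
\end{proof}

\begin{cor}\label{cases}
A foliation $\F$ has contact deformations of both signs if either
\begin{enumerate}
\item $\F$ is Reebless, $M\ne S^1\times S^2$, and $\pi_1(M)$ contains no $\Z^2$; or
\item $\F$ is $C^2$, has finitely many torus leaves, and is not a foliation by spheres, by planes, or by annuli.
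\end{enumerate}
\end{cor}

\begin{proof}
Sphere leaves are excluded in both cases by Reeb stability. In case (1), Theorem~\ref{facts}(2) and (3) exclude torus leaves and minimal sets of planes. Suppose there is a planar minimal set of annuli. A core curve $\gamma$ of a leaf has infinitely many nearby lifts in the same leaf, and two of them are homotopic in that leaf as oriented curves. The annulus between them in the leaf, together with the vertical annulus between them, defines a map of a torus into $M$. Every class on this torus is either a power of $\gamma$ or is represented by a closed transversal. By Theorem~\ref{facts}(2) the torus is $\pi_1$-injective, which is a contradiction.

In case (2), an exceptional minimal set has holonomy by Sacksteder's theorem \cite{S}. So a planar minimal set would be all of $M$, and this is excluded by Proposition~\ref{planar}.
\end{proof}

\section{Foliations with no deformation}\label{obstructions}

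We use the fact that a contact structure transverse to the fibers of $D^2\times\R$ has strictly monotone holonomy around $\partial D^2$. Counterclockwise, it is decreasing for a positive structure and increasing for a negative one \cite[\S1.3]{ET}. If $\xi_t$ is a deformation of a Lipschitz foliation, its holonomy along a fixed path is defined for small $t$, and is continuous in $t$ up to and including $t=0$.

The first lemma is due to Vogel \cite[Corollary 9.11]{V}. We include a short proof.

\begin{lemma}\label{linear}
A linear foliation of $T^3$ without compact leaves has no contact deformation.
\end{lemma}

\begin{proof}
Write the foliation as $\ker(dz-p\,dx-q\,dy)$ with $q$ irrational. The holonomies $a_t,b_t$ of a deformation around the $x$- and $y$-circles are lifts of circle homeomorphisms. For small $t>0$, the map $a_tb_ta_t^{-1}$ is everywhere greater than $b_t$ or everywhere less, yet the two have the same translation number. That number is therefore rational \cite[Proposition 11.1.9]{KH}. It is continuous in $t$, hence constant, and it tends to $q$. This is impossible.
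\end{proof}

The winding number in the next proof plays the role of Giroux torsion; compare \cite{V}.

\begin{lemma}\label{torus}
A foliation with a torus leaf has a Lipschitz blowup with no contact deformation.
\end{lemma}

\begin{proof}
Choose disjoint open intervals $B_0<B_1<B_2<\dots<B_\infty$ in $[0,1]$, and identify each with $\R$. Define commuting homeomorphisms $a,b$ of $[0,1]$, equal to the identity off these intervals, by
$$a(x)=x+\tfrac1{10}\sin2\pi x\ \text{ on every }B_j,\qquad b(x)=x+(-1)^j\ \text{ on }B_j,\qquad b(x)=x+1\ \text{ on }B_\infty.$$
Blow up the torus with this holonomy, and apply Proposition~\ref{model}. In each $B_j$ choose a compact interval $J_j$ at whose ends $a-\id$ has opposite signs. Let $J$ be the convex hull of $J_0\cup J_\infty$.

Suppose there is a deformation, with holonomies $a_t,b_t$. For small $t>0$ we have $a_tb_t>b_ta_t$ on $J$; the case of the opposite inequality is symmetric. So the plane curve $V_t=(a_t-\id,\,b_t-\id)$ misses the origin. For small $t$ it maps $J_0$ and $J_\infty$ into the upper half plane, and $a_t$ has fixed points in both. Its winding number along $J$, relative to the upper half plane, is thus independent of $t$.

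We compute this number. If $b_t(x)\le x$, then $b_t(a_t(x))<a_t(x)$. Hence, as we move upward across a component of $\{a_t>\id\}$, the sign of $b_t-\id$ cannot pass from negative to positive. Across a component of $\{a_t<\id\}$ it cannot pass from positive to negative. So every change of sign of $b_t-\id$ along the fixed set of $a_t$ contributes a clockwise half turn. The number of sign changes is therefore independent of $t$.

On the other hand, for each $j$ and all small enough $t$, the interval $J_j$ contains a fixed point of $a_t$ at which $b_t-\id$ has sign $(-1)^j$. So the number of sign changes tends to infinity, a contradiction.
\end{proof}

\begin{lemma}\label{annuli}
A foliation with a planar minimal set $X$ of annuli has a Lipschitz blowup with no contact deformation.
\end{lemma}

\begin{proof}
After blowing up one leaf, we may assume $X$ is transversely a Cantor set. Take a thin vertical annulus $\gamma\times I$ through a core curve $\gamma$ of a leaf of $X$, with $\partial I$ disjoint from $X$. As in the proof of Proposition~\ref{planar}, it meets $X$ in core curves of leaves. Let $\hat I=I\times\{\pm\}$, and let $T=(X\cap I)\times\{\pm\}$. We regard a point of $T$ as an oriented core curve. Let $b$ be the holonomy of $\gamma$ on $I\times\{+\}$, and of $\gamma^{-1}$ on $I\times\{-\}$.

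Define $\phi\colon T\to T$ by sending an oriented curve to the next one on its left in its leaf, with the parallel orientation. This curve exists because each end of each leaf is dense in $X$. The map $\phi$ has no periodic point. Since $X$ has no holonomy, $T$ is a finite disjoint union of clopen intervals $T_j$, on each of which $\phi$ is the holonomy $\phi_j$ across a fixed annulus.

The {\sl itinerary} of a point is the sequence of indices $j$ visited by its orbit. No itinerary is eventually periodic. Otherwise some composition of the increasing maps $\phi_j$ would have a monotone orbit, converging to a periodic point.

Blow up the leaves through the endpoints of the $T_j$, and one further leaf of $X$. In each, insert for the core curve a homeomorphism that moves some points up and some down. Then apply Proposition~\ref{model}. Replace each $T_j$ by a closed interval $I_j$ whose ends lie in the intervals inserted at the ends of $T_j$, at points where $b<\id$. Let $x$ be a point with $b(x)>x$ in an interval inserted in the further leaf. The $\phi$-orbit of $x$ stays in the interiors of the $I_j$, and its itinerary is not eventually periodic.

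Suppose there is a positive deformation, with holonomies $b_t$ and $\phi_{j,t}$, and let $\phi_t$ equal $\phi_{j,t}$ on $I_j$. For small $t$ we have $b_t(x)>x$, and $b_t<\id$ at the ends of every $I_j$. Cutting the $j$th annulus into a disk shows that $b_t\phi_{j,t}>\phi_{j,t}b_t$ for small $t>0$. Hence $\phi_t$ maps the compact set
$$P_t=\{y\in\textstyle\bigcup I_j: b_t(y)\ge y\}$$
into the open set $\{b_t>\id\}$. In particular, the orbit of $x$ never meets an end of an $I_j$. By continuity in $t$ and induction on the length of the orbit, $x$ has the same itinerary under $\phi_t$ as under $\phi$.

Now fix $t>0$. Only finitely many components of $\{b_t>\id\}$ meet $\phi_t(P_t)$. A component that meets some $I_j$ lies in it, and is mapped into a single component. So the itinerary of $x$ is eventually periodic, a contradiction. Negative deformations are excluded in the same way, with the two signs of $b-\id$ exchanged.
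\end{proof}

\begin{thm}\label{iff}
The following are equivalent.
\begin{enumerate}
\item $\F$ has no torus leaf and no planar minimal set.
\item Every foliation monotone equivalent to $\F$ has a positive contact deformation.
\item Every foliation monotone equivalent to $\F$ has a negative contact deformation.
\end{enumerate}
\end{thm}

\begin{proof}
Condition (1) is invariant under monotone equivalence. Indeed, each minimal set of a blowup maps onto a minimal set, and each minimal set arises in this way. Over a compact leaf, the minimal sets are leaves homeomorphic to it. Over any other minimal set $X$, a minimal set consists of unblown leaves and boundary leaves of the inserted products. Its leaves therefore map homeomorphically onto those of $X$, and it has holonomy exactly when $X$ does. So (1) implies (2) and (3) by Theorem~\ref{main}.

Suppose (1) fails. By Proposition~\ref{planar}, $\F$ has a sphere leaf, a torus leaf, a minimal set of planes, or a planar minimal set of annuli. In the first case $\F$ cannot even be approximated by contact structures \cite{ET}. The other three are covered, respectively, by Lemma~\ref{torus}, by Theorem~\ref{facts}(3) together with Lemma~\ref{linear}, and by Lemma~\ref{annuli}.
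\end{proof}

\begin{example}\label{phantom}
On $T^3$, write $\theta_\phi=\cos\phi\,dx+\sin\phi\,dy$, and fix $\phi_0$ with $\tan\phi_0$ irrational. Let $u(z)\ge0$ be a continuous function on the circle with exactly one zero, such that $\int dz/u<\infty$. The plane field $\ker(dz-u\,\theta_{\phi_0})$ is tangent to a $C^{1,0}$-foliation $\F$. The coordinate $\int dz/u$ shows that $\F$ is homeomorphic to a linear foliation without compact leaves, which has no deformation by Lemma~\ref{linear}.

However, $\F$ itself can be deformed. Let $u_t>0$ be smooth functions converging uniformly to $u$. Let $\phi_t$ be diffeomorphisms of the circle onto $\R/2\pi\Z$ that converge to the constant $\phi_0$ away from the zero of $u$. Then the forms $dz-u_t\theta_{\phi_t}$ are contact, with either sign according to the degree of $\phi_t$, and their kernels converge uniformly to $T\F$.
\end{example}

\end{document}
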